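\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\def\A{\mathbb{A}}
\def\Z{\mathbb{Z}}
\def\W{\mathbb{W}}
\def\g{\mathfrak{g}}
\def\V{\mathcal{V}}
\def\Hom{\mathrm{Hom}}
\def\ord{\mathrm{ord}}
\numberwithin{equation}{section}

\begin{document}

\title[First Occurrence and Central $L$-Values]{First Occurrence and Central $L$-Values for Theta Lifts on Higher Metaplectic Covering Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Friedberg and Ginzburg extended the classical theta lift to higher degree covers of symplectic and orthogonal groups. In this work we determine when their lift from the $2r$-fold cover of $Sp_{2n}$ to the $r$-fold cover of an odd orthogonal group is non-zero, for every odd $r\geq 3$. We assume that the cuspidal representation being lifted has no half-integral local exponents and satisfies a weak Ramanujan bound; it need not be generic. We prove the conservation relation for its local components and compute its first occurrence in every Witt tower. In particular, it lifts to some orthogonal group in $2n+1$ variables if and only if its standard $L$-function does not vanish at the center. No Siegel-Weil formula is known for these covers, and the proof does not use one.
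\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

A theta lift is defined by an integral, and to use it one must know when this integral is not zero. In the classical case the answer is arithmetic. Let $\pi$ be a cuspidal representation of the double cover of $Sp_{2n}$, and let $V$ run over a Witt tower of quadratic spaces of odd dimension. The first $V$ for which the lift of $\pi$ is non-zero is governed by the corresponding local questions and by the standard $L$-function of $\pi$. In dimension $2n+1$ the global obstruction is the central value. This is due to Waldspurger \cite{Wa} when $n=1$. The general theory was begun by Rallis \cite{Ra}, developed by Kudla-Rallis \cite{K-R} and M\oe glin \cite{Mo}, and completed by Gan-Qiu-Takeda \cite{G-Q-T} and Yamana \cite{Ya}. Its local counterpart is the conservation relation, proved in general by Sun and Zhu \cite{S-Z}.

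Friedberg and Ginzburg \cite{F-G2} constructed a theta lift for covers of higher degree. Their kernel is a Fourier-Jacobi coefficient of the theta representation of an $r$-fold cover of a large symplectic group, with $r$ odd. For split orthogonal groups they proved the tower property, and in the equal rank case they proved functoriality for unramified representations in general position. They also raised the question of first occurrence. In the sequel \cite{F-G3} they showed, assuming a conjecture on the theta representation, that the lift does not vanish on an entire tower, and they studied its Whittaker coefficients. As far as we know, no criterion for nonvanishing in terms of $L$-functions has been available for any $r>1$.

In this paper we give such a criterion for the lift from $Sp_{2n}^{(2r)}$ to $SO_k^{(r)}$ with $k$ odd. Let $\pi$ be genuine and cuspidal, and suppose it satisfies conditions (A) and (B) of Section~\ref{kernel}. At a finite place there are two towers of a given discriminant, and we show in Theorem~\ref{local} that the two first occurrences of $\pi_v$ add up to $4n+4$. Given a global tower, let $k_{\rm loc}$ be the largest of the local first occurrences. We show in Theorem~\ref{global} that the global first occurrence is
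$$\begin{cases}2n+3&\text{if $k_{\rm loc}=2n+1$ and the central $L$-value of $\pi$ is zero,}\\ k_{\rm loc}&\text{otherwise.}\end{cases}$$
It follows that the central value is non-zero exactly when $\pi$ lifts to some space of dimension $2n+1$ (Corollary~\ref{central}). This is the analogue of Waldspurger's theorem in every rank and for every odd $r$.

The classical proofs rest on the seesaw identity and the Siegel-Weil formula. Both come from the multiplicativity of the Weil representation, which the higher kernel lacks. We argue instead as follows. We lift $\pi$ to its first occurrence and then back to $Sp_{2n+2}$. The resulting function has a constant term with a single exponent, and this forces a zero or a pole of a global intertwining operator. To pass from this to $L$-values one must know exactly when a local intertwining operator can be responsible for the zero. We show that this happens only at a local first occurrence. The main point is that the two local towers cannot produce the same representation. We prove this by lifting to a very large symplectic group, where the quadratic space can be recovered from the wave front set.

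Several of these ideas have classical antecedents. The use of neighboring lifts and of poles of $L$-functions to prove nonvanishing is found in B\"ocherer and Schulze-Pillot \cite{B-S} and Roberts \cite{Ro}, and the link with Eisenstein series in M\oe glin \cite{Mo}. Proposition~\ref{constant} is an analogue of Kudla's filtration \cite{Ku}. Recovering the quadratic space is modelled on the theory of rank of Howe and Li \cite{Li}. Conservation is related to reducibility points in M\'\i nguez \cite{Mi} and Ma-Qiu-Zou \cite{M-Q-Z}. Our root exchanges are organized by the method of Gomez, Gourevitch and Sahi \cite{G-G-S1}, \cite{G-G-S2}.

The hypotheses are real restrictions. Condition (A) allows arbitrary supercuspidal components and tempered principal series at the finite places, including those dividing $2r$. It excludes components with half-integral exponents, such as the Steinberg representation of $Sp_2^{(2r)}$. Condition (B) is a bound towards the Ramanujan conjecture, expected to hold whenever $\pi$ is not CAP. We do not treat even $k$, and we do not prove an inner product formula.

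Section~\ref{groups} fixes the notation and collects the known results that we use. Section~\ref{kernel} describes the kernel and states the theorems. Section~\ref{orbits} concerns unipotent orbits. There we prove that the theta representation is small at every finite place; this was known at good places \cite{F-G2}, \cite{K-O-W}, but we need it at the places dividing $r$ as well. Section~\ref{tower} treats constant terms and shows that a first occurrence always exists. The local theorem is proved in Section~\ref{localsec} and the global theorem in Section~\ref{globalsec}.

\section{Groups and Covering Groups}\label{groups}

Fix an odd integer $r\geq3$, a number field $F$ containing the $r$-th roots of unity, and a nontrivial character $\psi$ of $F\backslash\A$. All archimedean places of $F$ are complex. We write $[H]=H(F)\backslash H(\A)$. Throughout, $W$ is a symplectic space of dimension $2n$ and $V$ is a quadratic space of odd dimension $k$. We use the $2r$-fold cover of $Sp(W)$ and the $r$-fold cover of $SO(V)$, as in \cite[Section 2]{F-G2}. All representations are genuine, unipotent groups are lifted canonically, and we omit the covers from the notation.

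We write $W^+$, $V^+$ for the result of adding a hyperbolic plane, and $W^-$, $V^-$ for the result of removing one. A {\it tower} is the set of spaces $V$ in a Witt class. We fix the discriminant once and for all. Over a $p$-adic field there are then two towers, split and non-split. A global tower is a collection of local towers of which an even number are non-split.

Let $P\subset Sp(W)$ and $Q\subset SO(V)$ be the stabilizers of isotropic lines, and let $r_P$, $r_Q$ be the normalized Jacquet functors. The blocks of a Levi subgroup commute in the cover, so we may use the usual notation $\times$ and $\rtimes$ for normalized induction. Put $\nu=|\cdot|^{1/r}$. An irreducible representation $\eta$ of the cover of $GL_1$ is determined by its central character, and its {\it exponent} is the real number $e$ such that $\eta\nu^{-e}$ is unitary. We call $\eta$ {\it half-integral} if $e\in\frac12+\Z$. The {\it leading exponents} of a representation of finite length are the exponents of the $GL_1$-factors in its image under $r_P$ or $r_Q$.

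We use the following facts. The first four concern a $p$-adic field.

\smallskip
(2a) A representation and its contragredient have the same leading exponents. By the geometric lemma, $r_P(\eta\rtimes\Sigma)$ is glued from $\eta\otimes\Sigma$, its Weyl conjugate $\eta^w\otimes\Sigma$, and terms whose exponents are leading exponents of $\Sigma$.

\smallskip
(2b) Let $\eta$ be half-integral, and let $\rho$ be a supercuspidal representation of some $GL_m$ which is not a half-integral representation of $GL_1$. Then the standard intertwining operator $\eta\times\rho\to\rho\times\eta$ is holomorphic and bijective (see \cite{K-P}, \cite{K-L-Z}). Hence half-integral factors may be moved to the front of any cuspidal support, keeping their order. In particular, an irreducible representation has a half-integral factor in its cuspidal support if and only if it has a half-integral leading exponent. If it has none we call it {\it primitive}.

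\smallskip
(2c) If $\pi_0$ is supercuspidal and $\eta\cong\eta^w$ is unitary, then the real numbers $s\neq0$ for which $\eta\nu^s\rtimes\pi_0$ is reducible form at most one pair $\pm s_0$. This is Silberger's theorem \cite{Si}; for covers see \cite{F-S}.

\smallskip
(2d) Let $\Sigma$ be irreducible. Call a nilpotent element $B$ {\it maximal} for $\Sigma$ if its orbit is maximal among those in the local character expansion. Then every degenerate Whittaker quotient of $\Sigma$ attached to $B$ is non-zero and finite dimensional. A nilpotent element supporting a non-zero degenerate Whittaker quotient lies in the closure of a maximal orbit. See M\oe glin-Waldspurger \cite{M-W1}, and Patel \cite{Pa} for covers. The orbits of an induced representation lie in the closures of the induced orbits \cite[II.1.3]{M-W1}. This follows from the formula for induced characters, which holds for covers.

\smallskip
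(2e) For a symplectic space $\W$ of dimension $2N$, let $\Theta=\Theta(\W)$ be the local or global theta representation of the $r$-fold cover of $Sp(\W)$. Its Jacquet module along the Borel subgroup is $\eta_0\nu^{-N}\otimes\cdots\otimes\eta_0\nu^{-1}$, where $\eta_0$ is trivial on the $r$-th powers. Its Jacquet modules and constant terms along maximal parabolic subgroups are of the form $\Theta_{GL_l}\otimes\Theta$. Here $\Theta_{GL_l}$ is a twist of the exceptional representation of Kazhdan and Patterson. See \cite{F-G1} and \cite[Section 4]{F-G2}. If $r\mid N$, then the global $\Theta$ has a non-zero Fourier coefficient attached to the orbit $(r^{2N/r})$ \cite[Theorem 1]{F-G2}.

\smallskip
(2f) The representation $\Theta_{GL_l}$ is generic, globally and locally, when $l\le r$. When $l>r$ it is not generic at the finite places prime to $r$ \cite{K-P}, and so it is not globally generic. It is then not generic at any finite place $v$. For otherwise we could take an automorphic form whose component at $v$ is a non-zero vector in the bottom piece of the mirabolic filtration. On the mirabolic subgroup at $v$, times the full group away from $v$, this form equals its Whittaker expansion, which is zero. By weak approximation the form vanishes identically, a contradiction.

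\section{The Integral Kernel and the Main Results}\label{kernel}

Identify $\g=\mathfrak{sp}(\W)$ with its dual by the trace form. A {\it datum} is a pair $(S,\phi)$, where $S\in\g$ is semisimple with rational eigenvalues and $\phi\in\g_{\geq-2}$. The subscripts refer to the eigenvalues of ${\rm ad}\,S$. The component $\phi_0$ of $\phi$ in $\g_{-2}$ is the {\it leading term}. The datum is {\it homogeneous} if $\phi=\phi_0$, and {\it neutral} if moreover $S$ and $\phi$ belong to an $\mathfrak{sl}_2$-triple.

Let $\mathfrak u=\g_{\geq1}$ and $U=\exp\mathfrak u$. The form $\phi([\cdot,\cdot])$ on $\g_1$ has radical $\g_1\cap\g^{\phi_0}$, where the superscript denotes the centralizer. So $\psi\circ\phi$ determines an oscillator representation $\rho$ of $U$. For a smooth local representation $\V$ we put
$$\V_{S,\phi}=(\V\otimes\rho^\vee)_U.$$
Globally, we integrate an automorphic form over $[U]$ against a theta function in $\rho^\vee$. In both cases the stabilizer of the datum acts, through the Weil representation on the second factor.

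Let $E_l$ be the irreducible representation of $\mathfrak{sl}_2$ of dimension $l$. We call a Jordan block of size $l$ an {\it $l$-chain}. Put $E=E_{r-1}$, which is symplectic, and
$$\W=W\oplus V\otimes E.$$
Let $(h,f)$ be the neutral datum given by the action of $\mathfrak{sl}_2$ on $E$, and set $\Omega_{V,W}=\Theta(\W)_{h,f}$. This is a representation of $SO(V)\times Sp(W)$. Globally it is a space of automorphic functions on this product. For split $V$ these functions are the kernels of \cite[Section 3]{F-G2}, up to the normalization of the form on $V$.

\begin{definition}
Let $\pi$ be an irreducible unitary cuspidal representation of $Sp(W)$. Its theta lift $\theta_V(\pi)$ is the span of the functions
$$g'\mapsto\int_{[Sp(W)]}\omega(g',g)\,\overline{\varphi(g)}\,dg,\qquad \omega\in\Omega_{V,W},\ \varphi\in\pi.$$
At a finite place, $\pi_v$ occurs in $V_v$ if $\sigma\otimes\pi_v$ is a quotient of $\Omega_{V_v,W_v}$ for some irreducible $\sigma$.
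\end{definition}

The lift $\theta_W(\sigma)$ of a cuspidal representation $\sigma$ of $SO(V)$ is defined by the same kernel.

In the Schr\"odinger model of $\rho^\vee$, the torus $GL_1\subset P$ acts on the value at zero by $\chi_V|\cdot|^{k/2}$. Here $\chi_V$ is a unitary genuine character of the double cover, depending only on $\psi$ and the discriminant. Put $\mu=\eta_0\chi_V$, so that $\mu^w\cong\mu$. Outside a finite set $\mathcal S$ of places, $\pi_v$ is the unramified constituent of $\mu\xi_1\times\cdots\times\mu\xi_n\rtimes1$ for unramified characters $\xi_i$ of $F_v^\times$. Put $t_{i,v}=\xi_i(\varpi_v^r)$ and
$$L^{\mathcal S}(s,\pi,\mu)=\prod_{v\notin\mathcal S}\prod_{i=1}^n(1-t_{i,v}q_v^{-s})^{-1}(1-t_{i,v}^{-1}q_v^{-s})^{-1}.$$
This is the standard $L$-function for the dual group $Sp_{2n}(\mathbb C)$. It has meromorphic continuation by Gao \cite{Gao}. Our hypotheses are the following.

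\smallskip
(A) For every finite $v$, the representation $\pi_v$ is primitive. For every complex $v$, it is a constituent of a principal series induced from characters $z^{a_i}\bar z^{b_i}$ with $ra_i\notin\frac12+\Z$.

\smallskip
(B) There is $\beta<\frac12$ such that $|t_{i,v}|^{\pm1}\le q_v^\beta$ for all $v\notin\mathcal S$.

\smallskip
For example, both conditions hold if each finite component is a constituent of a representation unitarily induced from a supercuspidal one, and each complex component is spherical and tempered.

\begin{theorem}\label{local}
Let $\pi$ be cuspidal, and let $v$ be a finite place at which $\pi_v$ is primitive. In each of the two local towers, $\pi_v$ occurs exactly in the spaces of dimension at least some finite $k_v$. The two values of $k_v$ add up to $4n+4$. If $\pi_v$ is a constituent of a principal series, then $k_v=2n+1$ in the split tower and $k_v=2n+3$ in the other.
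\end{theorem}

\begin{theorem}\label{global}
Suppose that $\pi$ satisfies {\rm (A)} and {\rm (B)}. Then $L^{\mathcal S}(s,\pi,\mu)$ is holomorphic at $s=\frac12$. Fix a global tower, and let $k_{\rm loc}$ be the maximum of the $k_v$ over the finite places. Put
$$k(\pi)=\begin{cases}2n+3&\text{if $k_{\rm loc}=2n+1$ and $L^{\mathcal S}(\frac12,\pi,\mu)=0$,}\\ k_{\rm loc}&\text{otherwise.}\end{cases}$$
Then for $V$ in this tower, $\theta_V(\pi)\neq0$ if and only if $\dim V\geq k(\pi)$. The lift in dimension $k(\pi)$ is cuspidal.
\end{theorem}

\begin{corollary}\label{central}
Suppose that $\pi$ satisfies {\rm (A)} and {\rm (B)}. Then $L^{\mathcal S}(\frac12,\pi,\mu)\neq0$ if and only if $\theta_V(\pi)\neq0$ for some $V$ of dimension $2n+1$ and the given discriminant. Such a $V$ is unique up to isometry.
\end{corollary}

\section{Root Exchange and Unipotent Orbits}\label{orbits}

In this section we work over a $p$-adic field unless otherwise stated. To keep track of Jacobians we put
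$$\V^\natural_{S,\phi}=|\det(\,\cdot\,;\mathfrak u/\mathfrak u^{\phi_0})|^{-1/2}\otimes\V_{S,\phi}.$$
For $(h,f)$ this twist is trivial.

Let $Z$ be semisimple with rational eigenvalues, commuting with $S$ and $\phi_0$, and put $S_t=S+tZ$. The group $U$ attached to $S_t$ changes only at finitely many $t$. We write $t^-$ and $t^+$ for values just below and just above $t$. The next lemma is the basic step of \cite{G-G-S1}, \cite{G-G-S2}.

\begin{lemma}\label{exchange}
Suppose that $(S_t,\phi)$ is a datum with leading term $\phi_0$, and that the radical of $\g_1$ has no negative $Z$-weights. Let $\mathfrak w$ be the part of the radical of positive $Z$-weight. Then $\V^\natural_{S_{t^-},\phi}$ is a smooth module for the abelian group $\mathfrak w$. Its twisted coinvariants at $\phi'\in\mathfrak w^*$ are
$$\V^\natural_{S_t,\phi+\phi'}\cong\V^\natural_{S_{t^+},\phi+\phi'}.$$
These identifications commute with the elements of the stabilizer that preserve the filtration by $Z$-weights.
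\end{lemma}

\begin{proof}
Decompose $\g_1$ by $Z$-weights. The groups for $t^-$ and $t^+$ have Lie algebras $\g_{>1}+\g_{1,\le0}$ and $\g_{>1}+\g_{1,\geq0}$. Modulo the radical, $\g_{1,<0}$ and $\g_{1,>0}$ are dual isotropic subspaces, orthogonal to $\g_{1,0}$. Now apply the Stone-von Neumann theorem. The Levi part acts on the coinvariants of an oscillator representation along an isotropic subspace $\mathfrak l$ through $|\det_{\mathfrak l}|^{1/2}$, and the normalization cancels this factor. The unitary factor, a Weil index, is the same for $t^-$ and $t^+$ when $\g_{1,0}$ is kept fixed.
\end{proof}

We refer to these coinvariants as {\it fibers}. A smooth $\mathfrak w$-module is zero if all its fibers are zero. Over the number field, the coefficient for $t^-$ is the sum of its Fourier series along $[\mathfrak w]$. As the vectors vary, the term indexed by $\phi'$ spans the same space of functions on the stabilizer as the coefficient for $(S_{t^+},\phi+\phi')$. This is global root exchange; see \cite[Section 7.1]{G-R-S} and \cite[Section 6]{G-G-S1}. A non-zero global coefficient gives a non-zero local functional, so local vanishing at one finite place implies global vanishing.

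Let $(h,f)$ be any neutral datum, with third element $f^+$. Let $\mathfrak s=\g^{f^+}$, so that $f+\mathfrak s$ is the Slodowy slice and $\mathfrak s$ is dual to $\g^f$. Suppose $Z$ centralizes the triple. Since $\g^f$ has no positive $h$-weights, Lemma~\ref{exchange} applies along $S_t=h+tZ$, and we may take the $\phi'$ in $\mathfrak s$. A component of $\mathfrak s$ of $h$-weight $j$ and $Z$-weight $-m<0$
$$\text{{\it appears} at $t=(j+1)/m$,}\qquad\text{and {\it matures} at $t=(j+2)/m$,}$$
when its weight reaches $-2$. We call the passage through successive fibers a {\it deformation}. It can be continued until a non-zero component matures. If the module is non-zero just before this, then $\V$ has a non-zero quotient for a datum whose leading term is $f$ plus the matured components.

Up to conjugation, every datum is reached by a deformation from a neutral datum for its leading term. Hence
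\begin{equation}\label{neutral}
\V_{S,\phi}\neq0\ \text{ implies that $\V$ has a non-zero quotient for a neutral datum of $\phi_0$.}
\end{equation}

\begin{lemma}\label{cyclic}
Let $(S,\phi)$ be homogeneous and let $l$ be even. Let $V'\subset\W$ be an $S$-stable subspace on which $\langle\phi^iu,u'\rangle$ is zero for $i<l-1$ and nondegenerate for $i=l-1$. Then there is a neutral datum $(h',f')$ of type $V'\otimes E_l\oplus(\text{trivial})$, with top weight space $V'$, such that $S-h'$ centralizes its triple. Moreover $\phi$ is conjugate into the slice at $f'$ by an element fixing $S$ and $V'$. If $\V_{S,\phi}\neq0$ then $\V_{h',f'}\neq0$.
\end{lemma}

\begin{proof}
The spaces $\phi^iV'$, $0\le i<l$, have an invertible triangular Gram matrix. Graded orthogonalization identifies their sum with $V'\otimes E_l$, preserving the flag. Then $\phi$ induces $f'$ on the successive quotients, and $\phi-f'$ has $h'$-weights at least $-1$. Every such element is conjugate into the slice by a unique element of the unipotent group of $h'$. By uniqueness this element commutes with $S$. Now deform along $Z=S-h'$. All components of $\phi-f'$ mature at $t=1$, so $\V_{S,\phi}$ is obtained from $\V_{h',f'}$ by taking fibers. Compare \cite[Theorem A]{G-G-S1}.
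\end{proof}

We will often move a chain to infinity. Suppose $(S,B)$ is homogeneous and $\W=C\oplus\W_0\oplus C^*$, with $C$ an isotropic $l$-chain of $B$. Let $Z_C$ act by $1,0,-1$ on the three summands. For large $t$, the module $\V^\natural_{S+tZ_C,B}$ is a coefficient of the normalized Jacquet module along $GL(C)\times Sp(\W_0)$, of Whittaker type on $GL(C)$. It is twisted by $|\det|^{1/2}$ on the centralizer of $B$ in the unipotent radical. Let $\lambda_j$ be the lengths of all the chains of $B$. On the scalars $a\in GL(C)$ this twist is
\begin{equation}\label{twist}
|a|^{d/2},\qquad d=\sum_j\min(\lambda_j,l)-2l+2\lceil l/2\rceil.
\end{equation}
The first two terms count the maps $\W_0\to C$ commuting with $B$. The last counts the symmetric maps $C^*\to C$, each of weight two.

The following proposition recovers the shape of an orbit from exponents.

\begin{proposition}\label{rank}
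Let $\kappa$ be an integer. For $b\geq0$ let $\Sigma_b$ be an irreducible representation of the $r$-fold or $2r$-fold cover of $Sp_{2n_b}$, where $n_b=n+b$. Put $e_b=\kappa/2-n_b$. Suppose that $\Sigma_b$ embeds in $Z_b\rtimes\Sigma_0$, where $Z_b$ is a twist of $\Theta_{GL_b}$ with exponents $e_b,\dots,e_1$. Suppose also that in every cuspidal Jacquet module of $\Sigma_b$ these $b$ factors appear in this order, the remaining factors coming from $\Sigma_0$.

Then for large $b$, every $B$ which is maximal for $\Sigma_b$ satisfies ${\rm rank}\,B^r=\kappa$, and the number of its $r$-chains tends to infinity with $b$.
\end{proposition}

\begin{proof}
All the terms $O(1)$ below are independent of $b$. By (2f) the orbits of $Z_b$ have parts at most $r$. So by (2d) the $\lambda_j$ are bounded. Call a length $l$ {\it frequent} if it occurs at least $2n+10$ times.

For frequent $l$, the centralizer of the $\mathfrak{sl}_2$-triple of $B$ has a symplectic or orthogonal factor of Witt index greater than $n+1$. It acts on the neutral quotient, which is finite dimensional. Its unipotent elements therefore act trivially, and its split torus acts with modulus one. Move $n+1$ chains of length $l$ to infinity. By (2d) we obtain a non-zero quotient of the neutral module.

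Choose a constituent of the Jacquet module along $GL_l^{n+1}$ which contributes to this quotient. Suppose one of its blocks contains $i$ of the factors with exponents $e_b,e_{b-1},\dots$. The scalars of that block act with modulus $|a|^{-in_b/r+O(1)}$. By \eqref{twist},
$$\sum_j\min(\lambda_j,l)=2in_b/r+O(1).$$
So for large $b$ the integer $i$ is the same for all the blocks. At most $n$ blocks can involve $\Sigma_0$, and so $i=l$.

The left side is at most $2n_b$, so every frequent $l$ is at most $r$. Taking the smallest frequent $l$, we find that the number of chains is $2n_b/r+O(1)$. Hence all but $O(1)$ chains have length $r$.

Finally take $l=r$ and the first block. Since $\sum_j\min(\lambda_j,r)=2n_b-{\rm rank}\,B^r$, the exact equation is
\begin{equation}\label{exact}
0=\tfrac12\left(2n_b-{\rm rank}\,B^r-r+1\right)+\tfrac1r\sum_{i=0}^{r-1}(e_b+i)=\tfrac12\left(\kappa-{\rm rank}\,B^r\right).
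\end{equation}
\end{proof}

\begin{corollary}\label{small}
At every finite place, $\Theta_{S,\phi}=0$ if $\phi_0^r\neq0$.
\end{corollary}

\begin{proof}
For $\W$ of large dimension, apply Proposition~\ref{rank} with $n=\kappa=0$, together with (2d) and \eqref{neutral}. A smaller theta representation is a Jacquet module of a larger one. A non-zero coefficient of the former gives one of the latter with the same leading term.
\end{proof}

\begin{lemma}\label{peel}
Let $(S,\phi)$ be a datum with $\phi_0^r=0$. Let $\W=C\oplus\W_0\oplus C^*$ be stable under $S$ and $\phi_0$. Suppose that $C$ is an isotropic sum of $r$-chains, generated by vectors in the highest eigenspace of $S$.
\begin{enumerate}
\item The unipotent elements of the stabilizer of positive $Z_C$-weight act trivially on $\Theta_{S,\phi}$. This module is zero if $\phi-\phi_0$ lies in the slice at $\phi_0$ and has a non-zero component of negative $Z_C$-weight.
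\item If $\phi=\phi_0$ and $C$ is a single chain, then $\Theta^\natural_{S,\phi}\cong\mathcal N\otimes\Theta(\W_0)^\natural_{S,\phi}$. The scalars of $GL(C)$ act on $\mathcal N$ with exponent $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the hypothesis on $C$, the elements of $\g^{\phi_0}$ of negative $Z_C$-weight have no positive $S$-weights. So we may deform along $Z_C$.

Let $\phi'\neq0$ be an element of the slice of negative $Z_C$-weight. We claim that $(\phi_0+\phi')^r\neq0$. Otherwise $\W$ is a module over $F_v[z]/(z^r)$, with $z=\phi_0+\phi'$, filtered with quotients $C^*$, $\W_0$, $C$. The two outer quotients are free, so the filtration splits. Then $\phi_0+\phi'$ is geometrically conjugate to $\phi_0$. But the slice meets this orbit only at $\phi_0$.

By Corollary~\ref{small}, only zero fibers survive in the deformation. This proves (1), since each of the unipotent elements in question is eventually integrated. For (2), let $t\to\infty$ and use (2e). The exponent is computed by \eqref{exact} with $\kappa=0$.
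\end{proof}

Suppose that $\phi$ has type $(r^a)$. Then every other element of its slice has non-zero $r$-th power. So (2e), Corollary~\ref{small} and global root exchange give the following.
\begin{equation}\label{top}
\text{The global coefficient of $\Theta$ is non-zero for every homogeneous datum of type $(r^a)$.}
\end{equation}

\section{Constant Terms and Existence of a First Occurrence}\label{tower}

We return to the datum $(h,f)$ that defines $\Omega_{V,W}$. The space $\mathfrak s$ has three kinds of components.
\begin{itemize}
\item The algebra $\mathfrak{so}(V)\oplus\mathfrak{sp}(W)$, of $h$-weight $0$.
\item The maps $A\otimes(f^+)^i$ on $V\otimes E$, with $1\le i\le r-2$, of $h$-weight $2i$.
\item The {\it links}, of $h$-weight $r-2$. A link is given by a map $X$ between $V$ and $W$. It sends the bottom of $V\otimes E$ to $W$, and $W$ to the top of $V\otimes E$.
\end{itemize}

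\begin{proposition}\label{constant}
Over a $p$-adic field there are exact sequences
\begin{gather}
0\to\mathcal J\to r_P\,\Omega_{V,W^+}\to\mu\nu^{k/2-n-1}\otimes\Omega_{V,W}\to0,\label{seqW}\\
0\to\mathcal J'\to r_Q\,\Omega_{V^+,W}\to\mu'\otimes\Omega_{V,W}\to0.\label{seqV}
\end{gather}
Here $\mu'\neq0$ is finite dimensional, of exponent $n-k/2$. Let $\mathcal R$ be the representation of $GL_1\times GL_1$ compactly induced from a certain representation of the diagonal of exponent $0$. Then $\mathcal J$ is the normalized induction from $Q$ of $\mathcal R\otimes\Omega_{V^-,W}$, and $\mathcal J'$ is the normalized induction from $P$ of $\mathcal R\otimes\Omega_{V,W^-}$. They are zero if $V^-$, resp.\ $W^-$, does not exist.

Globally, let $\sigma$ and $\pi$ be cuspidal.
\begin{enumerate}
\item The constant terms of $\theta_{W^+}(\sigma)$ along $P$, restricted to its Levi subgroup, span $\delta_P^{1/2}\mu\nu^{k/2-n-1}\otimes\theta_W(\sigma)$.
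\item If $\theta_V(\pi)\neq0$ then $\theta_{V^+}(\pi)\neq0$. The first non-zero lift of $\pi$ in a tower is cuspidal.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat two cases together. In the {\it symplectic case} we add to $W$ a hyperbolic plane with isotropic vector $x$. In the {\it orthogonal case} we add $Y\oplus Y^*$ to $V$, with $Y$ isotropic of any dimension. Let $Z$ define the corresponding parabolic subgroup, and deform along $h+tZ$. The components of $h$-weight $0$ appear by $t=1$, and all others later. So the unnormalized Jacquet module of $\Omega$ is $\Theta^\natural_{h+Z,f}$.

In the orthogonal case, suppose that non-zero components $A\otimes(f^+)^i$ are the first to mature, and that no non-zero link matures with them. One of them of $Z$-weight $-1$, or failing that one of weight $-2$, joins two $(r-1)$-chains in a subquotient. Applied to a top vector, the power $r-1+i$ of the leading term is then non-zero. Since $i\geq1$, the term vanishes by Corollary~\ref{small}. The components of this kind that appear before $t=r-1$ mature before $t=r$.

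In both cases the links appear at $t=r-1$ and mature at $t=r$. So the Jacquet module is glued from its fibers at the links. These are the vectors $X\in V$ in the symplectic case, and the maps $X:Y\to W$ in the orthogonal case. If the image of $X$ is not isotropic, then $f+X$ has a chain of length $r+1$, resp.\ $2r-1$, and the fiber is zero.

\smallskip
{\it The fiber at $X=0$.} Only zero fibers survive as $t\to\infty$. By (2e) we obtain $\Omega_{V,W}$ tensored with a Whittaker module of $\Theta_{GL_1}$, resp.\ a coefficient of $\Theta_{GL(Y\otimes E)}$. When $\dim Y=1$ the latter is the Whittaker module of $\Theta_{GL_{r-1}}$, which is non-zero by (2f).

To find the exponents, put $2N=2n+k(r-1)$. We multiply the character of the normalized Jacquet module of $\Theta$ by $|\det|^{1/2}$ on the centralizer of $f$ in the unipotent radical. We then divide by $\delta_P^{1/2}$, resp.\ $\delta_Q^{1/2}$. The resulting powers of $|a|$ are
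\begin{gather*}
-\frac{N+1}r+\frac{2n+2+k}2-(n+1)=\frac{k/2-n-1}r,\\
-\frac{(r-1)(N+r/2)}r+\frac{2N+r-1}2-\frac k2=\frac{n-k/2}r.
\end{gather*}
In the symplectic case the only unitary factors are $\eta_0$, from $\Theta$, and $\chi_V$, from the step at $t=0$. This gives the quotients in \eqref{seqW} and \eqref{seqV}.

\smallskip
{\it The fibers at $X\neq0$.} Put $S=h+rZ$ and $\phi=f+X$. Then $\phi$ has an isotropic sum $C$ of $r$-chains, generated in the highest eigenspace of $S$. In the symplectic case $C$ is spanned by $x$ and $X\otimes E$. In the orthogonal case it is spanned by $Y_1\otimes E$ and $X(Y)$, where $Y_1$ is a complement to $\ker X$.

We first check that Lemma~\ref{exchange} still applies at $t=r$, where the leading term changes. The space $\g_1$ consists of the maps of degree one from the part of $\W$ of one parity to the part of the other. In the symplectic case no such map commutes with $f$ or with $\phi$, because no non-zero vector of weight $1$ is killed by either. In the orthogonal case a commuting map is determined by where it sends the top of $V\otimes E$. The image may be any vector of weight $r-1$, and these vectors form a copy of $Y$. So for both $f$ and $\phi$ the radical is $\Hom(V,Y)$, and the two radicals have the same components of top $Z$-weight. It follows that $\g_{1,\le0}$ is still coisotropic modulo the radical, which is all that the proof of Lemma~\ref{exchange} requires.

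Now apply Lemma~\ref{peel}. Consider the parabolic subgroup of $SO(V)$, resp.\ $Sp(W)$, that stabilizes the image of $X$. Its unipotent radical fixes $X$ and acts trivially on the radical of $\g_1$. It therefore acts trivially on the fiber at $X$.

In the symplectic case, or when $\dim Y=1$, the non-zero $X$ form one orbit and the fiber is a multiple of the smaller $\Omega$. Write $k'$ and $2n'$ for the dimensions of the spaces defining this smaller $\Omega$. The diagonal torus in the stabilizer of $X$ acts on the fiber with modulus $|\det\mathfrak u^f|^{1/2}|\det\mathfrak u^\phi|^{-1/2}$. Counting the maps between chains of degree at least one gives the following powers of $|a|$.
$$\begin{array}{l|c|c}
&\det\mathfrak u^f&\det\mathfrak u^\phi\\ \hline
\text{symplectic}&(2n'+2)+(k'+2)&2\\
\text{orthogonal}&k'(r+1)/2+(2n'+2)+(r-1)&k'(r-1)/2+(r-1)
\end{array}$$
In both rows the difference is $k'+2n'+2$. So the modulus is $\delta_P^{1/2}\delta_Q^{1/2}$, and this gives $\mathcal J$ and $\mathcal J'$.

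\smallskip
{\it The global assertions.} The same steps express the constant term of a kernel function as a sum over rational $X$. Each term with $X\neq0$ is invariant under the above unipotent radical at one finite place. By strong approximation it is invariant under the adelic points. After unfolding, these terms pair to zero with a cusp form. The term $X=0$ gives (1).

It also shows that the constant term of the lift of $\pi$ along the stabilizer of $Y$ vanishes if $\theta_V(\pi)=0$. When $\dim Y=1$ the converse holds by (2f). This gives (2).
\end{proof}

\begin{corollary}\label{leading}
Suppose that $\sigma\otimes\Pi$ is a quotient of the local $\Omega_{V,W}$, with $\sigma$ irreducible and $\Pi$ of finite length.
\begin{enumerate}
\item Every leading exponent of $\Pi$ is either $k/2-n$ or a leading exponent of $\sigma$.
\item Let $\Pi$ be irreducible, and let $e$ be a leading exponent of $\sigma$. Then either $e$ is a leading exponent of $\Pi$, or $e=n+1-k/2$ and $\Pi$ occurs in $V^-$.
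\item If $\Pi$ is irreducible then it occurs in $V^+$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply \eqref{seqW} with $W$ in place of $W^+$. A leading exponent $e$ of $\Pi$ gives a non-zero map from $r_P\,\Omega_{V,W}$ to an irreducible representation of exponent $e$. If this map is zero on $\mathcal J$, then $e=k/2-n$. If not, $\sigma$ is a quotient of a representation induced from $Q$ whose $GL_1$-factor has exponent $-e$. By Frobenius reciprocity $e$ is a leading exponent of $\sigma^\vee$, and hence of $\sigma$.

Part (2) follows in the same way from \eqref{seqV}. That sequence also gives a non-zero map $\Omega_{V^+,W}\to(\mu'\rtimes\sigma)\otimes\Pi$. The target has finite length, and (3) follows.
\end{proof}

\begin{proposition}\label{stable}
Every cuspidal $\pi$ has a non-zero lift in every global tower.
\end{proposition}

\begin{proof}
Take $V=W\otimes E_{r+1}\oplus V_0\otimes E_r$, with $V_0$ chosen so that $V$ lies in the tower. Let $q$ be its form. Let $A\in\mathfrak{so}(V)$ and $Z\in\mathfrak{so}(V)$ be the lowering operator and the neutral element of this action of $\mathfrak{sl}_2$. Then $A^r$ has rank $2n$.

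On $V[z]/(z^r)$ define $\langle u,u'\rangle$ to be the coefficient of $z^{r-1}$ in
$$q\big((z+A)u(z),u'(-z)\big).$$
This form is alternating and $z$ is skew-adjoint. Let $\W'$ be the quotient by the radical, which is the kernel of $z+A$. On a chain of $A$ of length $l$, the operator $z+A$ has elementary divisors $1,\dots,1,z^l$. Every $l$ here is at least $r$. So $z$ has type $(r^a)$ on $\W'$, and $\dim\W'=k(r-1)+2n$.

Grade $\W'$ by $S$, giving $z^iu$ the weight $r-2-2i+m$ when $u$ has $Z$-weight $m$. The subspace $V$ satisfies the hypotheses of Lemma~\ref{cyclic} with $l=r-1$. So after normalizing the form on $E$ we may identify $\W'$ with $\W=W\oplus V\otimes E$, and $z$ with a homogeneous element $\phi\in f+\mathfrak s$. The complement $W$ is spanned, modulo $V\otimes E$, by the $z^{r-1}u$ with $u$ of $Z$-weight $r$. Thus it has weight $0$, and $S=h+Z$.

By homogeneity, $\phi$ has no component in $\mathfrak{sp}(W)$, and its link $X_0$ is a map from the top weight space $V_r$ of $Z$ to $W$. Since $V$ generates $\W$ under $\phi$, the map $X_0$ is onto. It is therefore bijective.

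Suppose that $\theta_V(\pi)=0$. Deform along $Z$, choosing at each step the fiber given by $\phi$. The first links appear at $t=(r-1)/r$. All earlier steps are centralized by $Sp(W)$. So the coefficient $\Psi$ reached just before this time is orthogonal to $\pi$, for all choices of data.

Expand $\Psi=\sum_X\Psi_X$, with $X\in\Hom(V_r,W)(F)$. Translating by the dual unipotent group, we get for $\varphi\in\pi$ and all adelic $w$
$$\int_{[Sp(W)]}\overline{\varphi(g)}\sum_X\Psi_X(g)\,\psi(\langle g^{-1}X,w\rangle)\,dg=0.$$
The left side is the Fourier transform of a finite measure on $\Hom(V_r,W)(\A)$. This measure is therefore zero.

Restrict it to the closed set of maps that pull back the symplectic form to the same form as $X_0$ does. The rational points of this set form one free $Sp(W)(F)$-orbit. We obtain $\overline{\varphi(g)}\,\Psi_{X_0}(g)=0$ for all $g$ and all data. So $\Psi_{X_0}=0$, and the coefficient of $\Theta$ for $(S,\phi)$ vanishes. This contradicts \eqref{top}.
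\end{proof}

\section{The Local First Occurrence}\label{localsec}

In this section we fix a finite place and drop it from the notation. Let $\pi$ be a primitive local component of a cuspidal representation. Put
$$s(V)=k/2-n-1\in\tfrac12+\Z,\qquad I(s)=\mu\nu^s\rtimes\pi.$$

Let $s\in\frac12+\Z$. By (2a), the part of $r_PI(s)$ with half-integral exponents is $\mu\nu^{s}\otimes\pi\oplus\mu\nu^{-s}\otimes\pi$. By (2b) every constituent of $I(s)$ accounts for at least one of these two terms, so $I(s)$ has length at most two. The standard intertwining operator $M(s):I(s)\to I(-s)$ corresponds under Frobenius reciprocity to the projection on the second term. It is therefore holomorphic at $s$, and its kernel is the largest submodule that does not have $-s$ as a leading exponent.

Let $\pi_0$ be the supercuspidal representation of a symplectic group in the support of $\pi$. By (2b), $M(s)$ is a restriction of a product of isomorphisms and of the operator for $\mu\nu^s\rtimes\pi_0$. So by (2c),
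\begin{equation}\label{onepoint}
\text{$M(s)$ is injective for all $s\in\tfrac12+\Z$, apart from at most one pair $\pm s_0$.}
\end{equation}

We say that $V$ is {\it critical} if $\sigma\otimes\pi$ is a quotient of $\Omega_{V,W}$ for some primitive $\sigma$. By Corollary~\ref{leading}(2), the first space of a tower in which $\pi$ occurs is critical.

\begin{lemma}\label{chain}
Let $V$ be critical and put $s=s(V)$. Then $s=\pm s_0$. For each $b$ there is an irreducible quotient $\Sigma_b$ of $\Omega_{V,W_b}$, where $W_b\supset W$ has dimension $2n+2b$, which depends only on $\pi$, $s$ and $b$. These representations satisfy the hypotheses of Proposition~\ref{rank} with $\kappa=k$.
\end{lemma}

\begin{proof}
Put $\Sigma_0=\pi$ and $e_b=s-b+1$. Suppose inductively that $\sigma\otimes\Sigma_{b-1}$ is a quotient of $\Omega_{V,W_{b-1}}$, and that $\Sigma_{b-1}$ has no half-integral leading exponent other than $e_{b-1}$. By \eqref{seqW} there is a non-zero map
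$$\Omega_{V,W_b}\to\sigma\otimes(\mu\nu^{e_b}\rtimes\Sigma_{b-1}).$$
Write its image as $\sigma\otimes\Sigma_b$. Since $\sigma$ is primitive, Corollary~\ref{leading}(1) shows that $e_b$ is the only half-integral leading exponent of $\Sigma_b$. By (2b) every constituent of $\Sigma_b$ has this leading exponent.

Now $e_b\neq-e_b$ and $e_b\neq e_{b-1}$. So by (2a) the part of $r_P(\mu\nu^{e_b}\rtimes\Sigma_{b-1})$ of exponent $e_b$ is irreducible. Thus $\Sigma_b$ is irreducible, and it is the unique constituent containing this part. It is therefore independent of $V$ and $\sigma$.

For $b=1$ we see that $\Sigma_1\subset\ker M(s)$, so $s=\pm s_0$. By (2b) and induction, the half-integral factors of any cuspidal Jacquet module of $\Sigma_b$ are $\mu\nu^{e_b},\dots,\mu\nu^{e_1}$, in this order. The irreducible representation of $GL_b$ having only this sequence is a twist of $\Theta_{GL_b}$. This gives the last assertion.
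\end{proof}

\begin{proposition}\label{type}
Two critical spaces of the same dimension are isometric.
\end{proposition}

\begin{proof}
Let $V$ be critical and let $b$ be large. We recover $V$ from $\Sigma_b$. Let $B$ be maximal for $\Sigma_b$. By Proposition~\ref{rank}, the symmetric form $\langle B^ru,u'\rangle$ is nondegenerate on a space $V'=W_b/\ker B^r$ of dimension $k$. Moreover $B$ has at least $2k$ chains of length $r$.

Choose weight vectors $u_1^0,\dots,u_k^0$ in the chains of length greater than $r$ that give a basis of $V'$. Choose generators $c_a,c_a^*$, $1\le a\le k$, of $r$-chains in duality, so that
$$\langle B^ic_a,c_{a'}^*\rangle=\delta_{a,a'}\delta_{i,r-1}.$$
Shifting the weights of these $r$-chains, we obtain a homogeneous datum $(S,B)$ for which $c_a$ and $u_a^0$ have the same weight. By (2d), $(\Sigma_b)_{S,B}\neq0$. Put
$$u_a=u_a^0+c_a+\sum_{a'}p_{a,a'}(B)c_{a'}^*.$$
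We choose the monomials $p_{a,a'}$ so that each of the two cross terms in $\langle B^iu_a,u_{a'}\rangle$ equals $-\frac12\langle B^iu^0_a,u^0_{a'}\rangle$, for all $i<r$. Then the $u_a$ are weight vectors and these pairings vanish for $i<r$. For $i=r$ they give the form of $V'$, because $B^r$ kills the $r$-chains.

By Lemma~\ref{cyclic}, $\Sigma_b$ has a non-zero quotient for the neutral datum $(h',f')$ of type $V'\otimes E_{r+1}\oplus(\text{trivial})$. Hence so does $\Omega_{V,W_b}$.

Now deform $(h,f)$ along $Z=h'$. The components in $\mathfrak{sp}(W_b)$ of $Z$-weight at most $-2$ appear by $t=\frac12$, before any link. So $\Theta_{h+h'/2,\,f+f'}\neq0$. A link of $Z$-weight $-m$ matures at $t=r/m$, and $m\le r$. Hence nothing non-zero matures before $t=1$. At $t=1$ the leading term is $f+f'+X$, where $X$ is given by a map $V'\to V$.

By Corollary~\ref{small}, the $r$-th power of this element vanishes for some $X$. From the top of $V'\otimes E_{r+1}$ to the bottom there are two paths of length $r$. One runs along $f'$, and the other runs through $V\otimes E$. They cancel only if $X$ pulls back the form of $V$ to $c$ times the form of $V'$. Here $c\neq0$ is a constant depending only on the normalizations of $E_{r\pm1}$. As the dimensions are equal, $V\cong cV'$. Since $\Sigma_b$ depends only on $\dim V$, the proposition follows.
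\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Each local tower is a component of a global one. By Propositions~\ref{stable} and \ref{constant}, the global representation has a non-zero cuspidal lift there. Projecting this lift to an irreducible summand shows that $\pi$ occurs in the local tower. By Corollary~\ref{leading}(3) it then occurs in all larger spaces.

The first occurrences in the two towers are critical. By Proposition~\ref{type} their dimensions differ. By Lemma~\ref{chain}, one has $s(V)=s_0$ and the other has $s(V)=-s_0$. So the dimensions add up to $4n+4$.

Suppose that $\pi$ is a constituent of a principal series, and that it is a quotient of $\Omega_{V,W}$. Its leading exponents are not half-integral, so in \eqref{seqW} only $\mathcal J$ can contribute. Hence $V$ is isotropic, and a primitive constituent of a principal series of $Sp(W^-)$ is a quotient of $\Omega_{V^-,W^-}$. By induction $V$ has Witt index at least $n$. The smaller first occurrence has dimension at most $2n+1$. It is therefore the split space of dimension $2n+1$.
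\end{proof}

The proof shows that the two first occurrences are the only critical spaces. This gives the result needed for the global theory.

\begin{proposition}\label{obstruction}
Suppose that $\sigma\otimes\pi$ is a quotient of $\Omega_{V,W}$, and put $s=s(V)$. Let $J\subset I(s)$ be a non-zero submodule such that $\sigma\otimes J$ is a quotient of $\Omega_{V,W^+}$. If $M(s)J=0$, then $V$ is the first occurrence of $\pi$ in its tower.
\end{proposition}

\begin{proof}
The submodule $J$ is irreducible and $-s$ is not one of its leading exponents. Suppose that $\sigma$ is not primitive. Corollary~\ref{leading}(2), applied to $\sigma\otimes\pi$, shows that $-s$ is a leading exponent of $\sigma$. Applied to $\sigma\otimes J$, it shows that either $-s$ is a leading exponent of $J$, or $-s=1-s$. Both are impossible. So $\sigma$ is primitive and $V$ is critical.
\end{proof}

\section{The Global First Occurrence}\label{globalsec}

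Let $\pi$ be cuspidal and satisfy (A) and (B). Let $I(s)=\mu\nu^s\rtimes\pi$ be the induced representation of $Sp(W^+)(\A)$. For $\Phi'\in I(0)$, extended to a flat section, let $\mathcal E(s,\Phi')$ be the Eisenstein series. Let $M(s)=\otimes_vM_v(s)$ be the intertwining operator. By the Gindikin-Karpelevich formula \cite{Gao}, the unramified places contribute
$$R(s)=\frac{L^{\mathcal S}(s,\pi,\mu)\,\zeta^{\mathcal S}(2s)}{L^{\mathcal S}(s+1,\pi,\mu)\,\zeta^{\mathcal S}(2s+1)}.$$

Let $s\in\frac12+\Z$ be positive. At a finite place, $M_v(s)$ is holomorphic and non-zero, by Section~\ref{localsec}. At a complex place it is a product of rank one operators. These are attached to characters $z^a\bar z^b$ with $a=s/r$ or $a=s/r\pm a_i$. By (A), none of these numbers $a$ is an integer. So $M_v(s)$ is holomorphic and injective.

It follows that $M$ and $R$ have the same order at $s$, and this order does not depend on $\mathcal S$. By (B),
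\begin{equation}\label{orders}
\ord_sR=0\ \text{ for }s\geq\tfrac32,\qquad\ord_{1/2}R=\ord_{1/2}L^{\mathcal S}(s,\pi,\mu)-1.
\end{equation}
The poles of $M(s)$ on the positive real axis are simple \cite[IV.3.11]{M-W2}. So $L^{\mathcal S}(s,\pi,\mu)$ is holomorphic at $\frac12$.

Write $\langle\cdot,\cdot\rangle$ for the inner product of sections restricted to the maximal compact subgroup. The following lemma is a form of the Maass-Selberg relation.

\begin{lemma}\label{maass}
Let $s_1\neq0$ be real. Let $\mathcal F$ be a smooth automorphic function of uniform moderate growth on $Sp(W^+)$. Suppose that the projection of its constant term along $P$ to $\mu\otimes\pi$ is a non-zero element $\Phi$ of $I(s_1)$. If $s_1<0$, then $M(s)$ has a pole at $-s_1$. If $s_1>0$, then for every $\Phi'$,
\begin{equation}\label{inequality}
\ord_{s_1}\langle\Phi,M(\bar s)\Phi'\rangle>\min\big(0,\ord_{s_1}M(s)\Phi'\big).
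\end{equation}
\end{lemma}

\begin{proof}
For ${\rm Re}(s)$ large, the truncation $\Lambda^T\mathcal E(s,\Phi')$ is a pseudo-Eisenstein series. It is formed from the section $\Phi'$ below height $T$ and the section $-M(s)\Phi'$ above it. Unfolding gives, for suitable measures,
$$\int\mathcal F\cdot\overline{\Lambda^T\mathcal E(\bar s,\Phi')}=\frac{T^{s_1+s}}{s_1+s}\langle\Phi,\Phi'\rangle+\frac{T^{s_1-s}}{s_1-s}\langle\Phi,M(\bar s)\Phi'\rangle.$$
The truncated series is rapidly decreasing, so this identity continues to all $s$. The poles of the left side are no worse than those of $M(s)\Phi'$ \cite[IV.1.9]{M-W2}. Now compare the two sides at $s=|s_1|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
By Propositions~\ref{stable} and \ref{constant}, there is a first space $V$ in the tower with $\theta_V(\pi)\neq0$. This lift is cuspidal, and all later lifts are non-zero. Put $k=\dim V$ and $s_1=k/2-n-1$.

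Let $\sigma$ be an irreducible cuspidal representation that is not orthogonal to $\theta_V(\pi)$. Then $\sigma_v\otimes\pi_v$ is a quotient of $\Omega_{V_v,W_v}$ at every finite place. By Theorem~\ref{local},
$$k\geq k_{\rm loc}\geq2n+1.$$

The space $\theta_W(\sigma)$ is not orthogonal to $\pi$. For $\mathcal F\in\theta_{W^+}(\sigma)$, take the constant term along $P$ and project it to $\mu\otimes\pi$. By Proposition~\ref{constant}(1), this defines a non-zero map
\begin{equation}\label{themap}
\Omega_{V,W^+}\otimes\bar\sigma\to I(s_1).
\end{equation}
It is invariant under $SO(V)$ and equivariant under $Sp(W^+)$. Lemma~\ref{maass} applies to each non-zero $\Phi$ in its image.

Suppose that $k=2n+1$. Then $s_1=-\frac12$, so $M(s)$ has a pole at $\frac12$. By \eqref{orders}, $L^{\mathcal S}(\frac12,\pi,\mu)\neq0$.

Suppose now that $k>k_{\rm loc}$, so that $s_1\geq\frac12$. Choose factorizable data with non-zero image $\Phi$ under \eqref{themap}. Enlarge $\mathcal S$ so that these data are unramified outside it. Fix a finite place $v\in\mathcal S$, and vary the data at $v$ only. Composing with linear forms on the other factors, we obtain non-zero maps $\Omega_{V_v,W_v^+}\to\sigma_v\otimes I_v(s_1)$. Since $k>k_v$, Proposition~\ref{obstruction} shows that $M_v(s_1)$ does not kill their images. So we may choose the data at $v$ such that $M_v(s_1)\Phi\neq0$.

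Repeat this with the new map, at each finite place of $\mathcal S$ in turn. The archimedean operators are injective. We obtain $\Phi$, unramified outside $\mathcal S$, with
$$\Big(\bigotimes_{v\in\mathcal S}M_v(s_1)\Big)\Phi\neq0.$$
The intertwining operators are self-adjoint at real points. So there is a $\Phi'$, unramified outside $\mathcal S$, for which both orders in \eqref{inequality} equal $\ord_{s_1}R$. Hence $\ord_{s_1}R>0$. By \eqref{orders}, $s_1=\frac12$ and $L^{\mathcal S}(s,\pi,\mu)$ vanishes at $\frac12$. Thus $k=2n+3$ and $k_{\rm loc}=2n+1$.

We have shown that $k=k_{\rm loc}$ except when $k_{\rm loc}=2n+1$ and the central value is zero. In that case $k\neq2n+1$, and so $k=2n+3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{central}]
By Theorem~\ref{local}, at each finite place exactly one tower has $k_v\le2n+1$, and it is the split tower at almost all places. This proves the uniqueness of $V$. If these local towers come from a global one, then the corollary follows from Theorem~\ref{global}. Suppose they do not. Then $\pi$ has no non-zero lift in dimension $2n+1$, and we must show that the central value is zero.

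Change the local tower at one place $v_0$ where $\pi$ is unramified. This gives a global tower with $k_{\rm loc}=2n+3$. By Theorem~\ref{global} the first occurrence is at $s_1=\frac12$. As in the last proof, we find $\Phi$ in the image of \eqref{themap} that is not killed by the product of the $M_v(\frac12)$ over $v\in\mathcal S$, $v\neq v_0$. If $M_{v_0}(\frac12)$ does not kill the result either, we conclude as before.

Otherwise the result lies in $K=\ker M_{v_0}(\frac12)$, tensored with the other factors. By the Gindikin-Karpelevich formula and (A), the scalar $M_{v_0}(-s)M_{v_0}(s)$ has a simple zero at $\frac12$. Also $M_{v_0}(-s)$ is holomorphic there. Hence the derivative of the Hermitian form $\langle\cdot,M_{v_0}(s)\,\cdot\rangle$ at $\frac12$ is nondegenerate on $K$.

So we may choose $\Phi'$, with component in $K$ at $v_0$, such that
$$\ord_{1/2}\langle\Phi,M(\bar s)\Phi'\rangle=\ord_{1/2}R+1,\qquad\ord_{1/2}M(s)\Phi'\geq\ord_{1/2}R+1\geq0.$$
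By \eqref{inequality}, $\ord_{1/2}R+1>0$. By \eqref{orders} this says that $L^{\mathcal S}(\frac12,\pi,\mu)=0$.
\end{proof}

\end{document}
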